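\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\begin{center}
{\Large\bf A Cauchy law for quasi-periodic transfer matrices\\[1mm]
with positive Lyapunov exponent}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $A_N$ be the transfer matrices of a one-frequency Schr\"odinger operator with analytic potential, at an energy of the spectrum where the Lyapunov exponent $L$ is positive. We determine the fluctuations of $\log\|A_N\|$ around $NL$. For every Diophantine frequency, and outside a set of energies of Hausdorff dimension zero, they agree up to boundary terms with those of the logarithm of a product of sines. Combining this with a joint equidistribution result for Farey fractions, we prove that for almost every energy, and for random frequency and phase, $(\log\|A_N\|-NL)/\log N$ converges to a mixture of Cauchy laws. We give an integral formula for the scale. For typical potentials it depends only on Avila's acceleration, and for the almost Mathieu operator it is an absolute constant.
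\end{abstract}

\section{Introduction}

The logarithm of the norm of a product of $N$ independent random matrices grows linearly and, under mild assumptions, has Gaussian fluctuations of size $\sqrt N$ \cite{FK60,LeP82}. For products driven by an irrational rotation, bounds on the corresponding fluctuations are a basic tool in the theory of Anderson localization \cite{BG00,GS01,GS08}. The difficult case is that of an energy in the spectrum with positive Lyapunov exponent, where hyperbolicity is not uniform. There, for almost every frequency, the estimates of M.~Goldstein and W.~Schlag \cite[Th.~5.1]{GS01}, \cite[Prop.~4.3]{GS08} bound the fluctuations by a power of $\log N$. To our knowledge, neither their true order nor a limit law has been established for any potential. In the commutative setting, H.~Kesten \cite{Kes60} proved that the discrepancy of a random rotation with respect to an interval has order $\log N$ and a Cauchy limit law.

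This paper proves an analogue of Kesten's theorem for Schr\"odinger transfer matrices with any analytic potential. Let $\TT=\RR/\ZZ$ and let $v:\TT\to\RR$ be analytic and nonconstant. For an irrational $\alpha\in[0,1]$ and $\theta\in\TT$, consider the operator on $\ell^2(\ZZ)$
$$
(H_{\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+v(\theta+n\alpha)\psi(n).
$$
Its spectrum $\Sigma_\alpha$ does not depend on $\theta$. Its \emph{transfer matrices} at the energy $E$ are
$$
A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad
A_N(\theta)=A(\theta+(N-1)\alpha)\cdots A(\theta+\alpha)A(\theta).
$$

The result is simplest for the almost Mathieu operator, $v(\theta)=2\lambda\cos2\pi\theta$ with $\lambda>1$, so we state that case first. The general statements are Theorems \ref{th:product} and \ref{th:cauchy} and Corollary \ref{cor:scale}. For this potential the set $\mathcal S=\{(\alpha,E):E\in\Sigma_\alpha\}$ has positive area \cite{Las93}, and the Lyapunov exponent equals $\log\lambda$ on it. Let $\Cl(x)=\sum_{h\geq1}h^{-2}\sin2\pi hx$ be the Clausen function.

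\begin{theorem}\label{th:intro}
Let $v(\theta)=2\lambda\cos2\pi\theta$ with $\lambda>1$. Let $(\alpha,E)$ have any absolutely continuous law on $\mathcal S$, and let $\theta$ be uniform in $\TT$ and independent of $(\alpha,E)$. Then for every $x\in\RR$,
$$
\lim_{N\to\infty}\mathbb P\Big(\frac{\log\|A_N(\theta)\|-N\log\lambda}{\log N}\leq x\Big)
=\frac12+\frac1\pi\arctan\frac x{\gamma_1}.
$$
In addition:
\begin{itemize}
\item the scale is the absolute constant
$$
\gamma_1=\frac3{\pi^2}\int_{\TT^3}\big|\Cl(x_1+y)-\Cl(x_1)+\Cl(x_2+y)-\Cl(x_2)\big|\,dx_1\,dx_2\,dy\,;
$$
\item for almost every fixed $E$, the same limit holds when $\alpha$ has any absolutely continuous law on $\{\alpha:E\in\Sigma_\alpha\}$.
\end{itemize}
\end{theorem}

The proof has two parts. Section \ref{sec:product} reduces the matrix product to a scalar one. Its input is a theorem from a recent preprint of L.~Ge and S.~Jitomirskaya \cite{GJ26}: a typical energy is an eigenvalue for exactly $2\kappa$ orbits of phases, where $\kappa$ is the acceleration. We show that these orbits account for all but a polylogarithmic number of the zeros of a holomorphic function comparable to $\|A_N\|$. This is precise enough to solve a cohomological equation in $L^2$. The study of zeros in the phase variable goes back to \cite{GS08}, and their number was related to the acceleration by R.~Han and W.~Schlag \cite{HS22}. The closest earlier formula is the factorization of the trace of $A_N$ over its zeros, up to a factor $e^{o(N)}$, in \cite[\S3.1]{GJ26}. For eigenfunctions of the almost Mathieu operator at the golden mean, J.~Ketoja and I.~Satija \cite{KS95} observed numerically that the fluctuations are governed by the strong coupling limit.

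Section \ref{sec:law} treats the scalar product. As in the work of D.~Dolgopyat and B.~Fayad \cite{DF20}, the Cauchy law comes from a Poisson process of small denominators. The additional difficulty is that the singularities of our scalar product move with $\alpha$, in a way that is not explicit and is defined only on a measurable set of frequencies. We handle this through the joint equidistribution of Farey fractions and certain nonlinear phases attached to them. Section \ref{sec:scale} computes the scale of the limit law.

\section{A product formula for the norm}\label{sec:product}

We write $e(x)=e^{2\pi ix}$, $\|x\|_\TT$ for the distance from $x$ to $\ZZ$, $|B|$ for the Lebesgue measure of a set $B$, and
$$
S_Nf(\theta)=\sum_{n=0}^{N-1}f(\theta+n\alpha),\qquad G(\theta)=\log|2\sin\pi\theta|.
$$
A frequency $\alpha$ is \emph{Diophantine} if $\|n\alpha\|_\TT\geq c|n|^{-C}$ for some $c,C>0$ and all $n\neq0$. In that case $S_Nf=N\int f+O(1)$ for every analytic $f$. Set
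$$
L_y=\lim_{N\to\infty}\frac1N\int_\TT\log\|A_N(\theta+iy)\|\,d\theta .
$$
The \emph{Lyapunov exponent} is $L=L(\alpha,E)=L_0$, and we let
$$
\mathcal S_+=\{(\alpha,E):E\in\Sigma_\alpha,\ L(\alpha,E)>0\}.
$$
We use the following three standard facts.
\begin{enumerate}
\item[(F1)] \emph{Acceleration} \cite{Avi15}. For $(\alpha,E)\in\mathcal S_+$ there are an integer $\kappa=\kappa(\alpha,E)\geq1$ and $y_0>0$ such that $L_y=L+2\pi\kappa|y|$ for $|y|<y_0$. For $0<|y|<y_0$ the cocycle $A(\cdot+iy)$ is uniformly hyperbolic, and its stable and unstable directions are holomorphic in $\theta+iy$.
\item[(F2)] \emph{Large deviations} \cite{BG00}. If $\alpha$ is Diophantine, there is $\sigma\in(0,1)$ such that for every $\varepsilon>0$ and all large $n$, we have $\big|\log\|A_n(\theta)\|-nL\big|\leq\varepsilon n$ outside a set of $\theta\in\TT$ of measure at most $e^{-n^\sigma}$.
\item[(F3)] \emph{Avalanche principle} \cite{GS01}. Let $B_1,\dots,B_n\in\SL_2(\RR)$ and put $\delta_j=\log\|B_{j+1}\|+\log\|B_j\|-\log\|B_{j+1}B_j\|$. If $\|B_j\|\geq\Lambda>n$ and $\delta_j<\frac12\log\Lambda$ for all $j$, then $\log\|B_n\cdots B_1\|=\sum_j\log\|B_j\|-\sum_j\delta_j+O(n/\Lambda)$.
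\end{enumerate}
We also use the following theorem.

\begin{theorem}[{\cite[Th.~1.1 and 1.2]{GJ26}}]\label{th:GJ}
Let $\alpha$ be Diophantine and $\Sigma_\alpha^+=\{E\in\Sigma_\alpha:L(\alpha,E)>0\}$. For almost every $\theta$, the operator $H_{\alpha,\theta}$ has pure point spectrum on $\Sigma_\alpha^+$. For every $E\in\Sigma_\alpha^+$ outside a set of Hausdorff dimension zero, there are $\theta_1,\dots,\theta_{2\kappa}\in\TT$ and $c,C>0$ such that:
\begin{enumerate}
\item[\rm(i)] $E$ is an eigenvalue of $H_{\alpha,\theta}$ if and only if $\theta\in\theta_j+\alpha\ZZ$ for some $j$, and the eigenfunctions decay exponentially;
\item[\rm(ii)] $\|\theta_i-\theta_j-n\alpha\|_\TT\geq c(1+|n|)^{-C}$ for all $i\neq j$ and $n\in\ZZ$.
\end{enumerate}
\end{theorem}

We call $(\alpha,E)\in\mathcal S_+$ \emph{regular} if $\alpha$ is Diophantine and (i) and (ii) hold. For the rest of this section we fix a regular pair. Constants may depend on $v$, $\alpha$ and $E$. We set
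$$
P(\theta)=\sum_{j=1}^{2\kappa}G(\theta-\theta_j).
$$

\subsection{The norm as the modulus of a holomorphic function}

Define
$$
F_N(\theta)=\begin{pmatrix}1&-i\end{pmatrix}A_N(\theta)\begin{pmatrix}1\\i\end{pmatrix}.
$$
If $a,b,c,d$ are real and $ad-bc=1$, then $|a+d+i(b-c)|^2=a^2+b^2+c^2+d^2+2$. Hence
\begin{equation}\label{eq:modulus}
|F_N(\theta)|=\|A_N(\theta)\|+\|A_N(\theta)\|^{-1}\qquad(\theta\in\TT).
\end{equation}

\begin{lemma}\label{lem:additive}
There are $f,a_0\in L^2(\TT)$ with $\int f=L$ such that the $L^2$ norm of $\log\|A_N\|-S_Nf-a_0$ decays faster than every power of $N$. The same holds with $\log|F_N|$ in place of $\log\|A_N\|$.
\end{lemma}

\begin{proof}
Put $f_n(\theta)=\log\|A_{n+1}(\theta-n\alpha)\|-\log\|A_n(\theta-n\alpha)\|$, so that
$$
\log\|A_N(\theta)\|=\sum_{n=0}^{N-1}f_n(\theta+n\alpha).
$$
Any $B\in\SL_2(\RR)$ can be written $\|B\|(uw^{\mathsf T}+O(\|B\|^{-2}))$ with unit vectors $u,w$. For $X,Y$ in a compact subset of $\SL_2(\RR)$, this gives
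$$
\log\|XBY\|=\log\|B\|+\log\|Xu\|+\log\|Y^{\mathsf T}w\|+O(\|B\|^{-2}).
$$
Apply this to $B=A_n(\theta-n\alpha)$, with $X\in\{I,A(\theta)\}$ and $Y\in\{I,A(\theta-(n+1)\alpha)\}$. We obtain $|f_{n+1}(\theta)-f_n(\theta)|\leq C\|A_n(\theta-n\alpha)\|^{-2}$. By (F2), the right side has $L^2$ norm $O(e^{-n^\sigma/2})$. Thus $f_n$ converges in $L^2$ to some $f$, faster than every power of $n$, and we take $a_0=\sum_{n\geq0}(f_n-f)(\cdot+n\alpha)$. Integrating and dividing by $N$ gives $\int f=L$. The last claim follows from \eqref{eq:modulus} and the same bound on $\|A_N\|^{-2}$.
\end{proof}

The next lemma is a variant of the zero counts in \cite{HS22} and \cite[\S3.1]{GJ26}. Zeros are counted in $\CC/\ZZ$, with multiplicity.

\begin{lemma}\label{lem:count}
There are $\rho>\rho'>0$ such that the following holds for large $N$. The function $F_N$ has $2\kappa N+O(1)$ zeros $z$ in the strip $|\Im\theta|\leq\rho$, and they all satisfy $|\Im z|\leq\rho'$. On the boundary of the strip,
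\begin{equation}\label{eq:boundary}
\log|F_N|=NL+2\pi\kappa\rho N+O(1).
\end{equation}
The function
\begin{equation}\label{eq:harmonic}
\eta_N(\theta)=\log|F_N(\theta)|-NL-\sum_zG(\theta-z)
\end{equation}
is harmonic in the strip, and its derivative along $\TT$ is $O(N)$.
\end{lemma}

\begin{proof}
Since $v$ is nonconstant, no line of $\CC^2$ is invariant under all the matrices $A(\theta)$. So the stable and unstable directions in (F1) are nonconstant holomorphic maps on each of the strips $0<\pm\Im\theta<y_0$. Choose $0<\rho'<\rho<y_0$ such that on the bands $\rho'\leq|\Im\theta|\leq\rho$ both directions avoid the lines spanned by $(1,0)$, $(1,i)$ and $(1,-i)$.

On these bands the unstable direction is spanned by $u=(U,1)^{\mathsf T}$ with $U$ holomorphic and $U\neq i$. Comparing second coordinates gives $A(\theta)u(\theta)=U(\theta)u(\theta+\alpha)$, so $U$ does not vanish. The unstable component of $(1,i)^{\mathsf T}$ is $c(\theta)u(\theta)$, with $c$ holomorphic and nonvanishing. Hence, uniformly on the bands,
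$$
F_N(\theta)=(1+o(1))\,c(\theta)\,\big(U(\theta+N\alpha)-i\big)\prod_{n=0}^{N-1}U(\theta+n\alpha).
$$
In particular $F_N$ has no zero there. The mean of $\log|U|$ on the line $\Im\theta=y$ is $L_y=L+2\pi\kappa|y|$. As $\alpha$ is Diophantine, \eqref{eq:boundary} follows. Differentiating this mean in $y$ shows that $U$ has winding number $\mp\kappa$ on the line $\Im\theta=\pm\rho$. The argument principle now gives the number of zeros. Finally $\eta_N=O(N)$ on the boundary of the strip, and the maximum principle and the interior gradient estimate give the last claim.
\end{proof}

\subsection{Location of the zeros and the cohomological equation}

Set $\ell=\lceil(\log N)^{2/\sigma}\rceil$ and $d=\ell^2$.

\begin{lemma}\label{lem:location}
Fix $\tau\geq2$ and put $r=N^{-\tau}$. If $N$ is large, then for every $j$ and every integer $n\in[d,N-d]$, the function $F_N$ has a zero within distance $r$ of $\theta_j-n\alpha$.
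\end{lemma}

\begin{proof}
Put $\theta^*=\theta_j-n\alpha$, and consider on $\TT$ the function
$$
\Delta(\theta)=\log\|A_{N-n}(\theta+n\alpha)\|+\log\|A_n(\theta)\|-\log\|A_N(\theta)\|.
$$

We first bound $\Delta$ from above on most of $\TT$. Cut $[0,n)$ and $[n,N)$ into blocks of lengths between $\ell$ and $2\ell$. Apply (F2) with $\varepsilon=L/100$ to each block and to each union of two adjacent blocks. Outside a set of measure $2Ne^{-(\log N)^2}$, the matrices of the blocks then satisfy the assumptions of (F3) with $\Lambda=e^{L\ell/2}$, and all $\delta_j$ are at most $L\ell/10$. When we apply (F3) to the three products in $\Delta$, all main terms cancel except the $\delta_j$ at the junction $n$. Therefore
\begin{equation}\label{eq:typical}
\big|\{\theta\in\TT:\Delta(\theta)>L\ell\}\big|\leq2Ne^{-(\log N)^2}.
\end{equation}

Next we bound $\Delta(\theta^*)$ from below. Let $X=A_{N-n}(\theta_j)$ and $Y=A_n(\theta^*)$. The eigenfunction at $\theta_j$ provides a unit vector $w\in\RR^2$ with $\|Xw\|+\|Y^{-1}w\|\leq Ce^{-cd}$. If $w'$ is a unit vector orthogonal to $w$, then $\|Y^{\mathsf T}w'\|=\|Y^{-1}w\|$. Inserting $I=ww^{\mathsf T}+w'w'^{\mathsf T}$ between $X$ and $Y$ gives
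$$
\|XY\|\leq\|Xw\|\,\|Y\|+\|X\|\,\|Y^{-1}w\|\leq Ce^{-cd}\|X\|\,\|Y\|.
$$
Hence $\Delta(\theta^*)\geq cd-C$.

Suppose now that $F_N$ has no zero within distance $r$ of $\theta^*$. Let $J$ be the real interval of length $r/N$ centred at $\theta^*$. By Lemma \ref{lem:count}, the derivative of $\log|F_N|$ on $J$ is $O(N/r)$, so $\log|F_N|$ varies by $O(1)$ on $J$.

Apply Lemma \ref{lem:count} also to both factors of $Q(\theta)=F_{N-n}(\theta+n\alpha)F_n(\theta)$. Represent each zero $z$ of $Q$ in the strip so that $|\Re z-\theta^*|\leq\frac12$. Then $G(\theta-z)-\log|\theta-z|$ has bounded derivative on $J$. So on $J$ the function $|Q|$ is within a bounded factor of the modulus of a polynomial of degree $O(N)$. By Markov's inequality for the derivative of a polynomial, this modulus is at least half its maximum on a subinterval of length at least $c|J|/N^2$. On that subinterval $|Q|\geq c|Q(\theta^*)|$. By \eqref{eq:modulus}, we get $\Delta\geq cd-C$ on a set of measure at least $cN^{-\tau-3}$. Since $d=\ell^2$, this contradicts \eqref{eq:typical} for large $N$.
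\end{proof}

We can now prove the product formula.

\begin{theorem}\label{th:product}
Let $(\alpha,E)$ be regular. There are $a,b\in L^2(\TT)$ such that
$$
\log\|A_N(\theta)\|=NL+\sum_{j=1}^{2\kappa}\sum_{n=0}^{N-1}\log\big|2\sin\pi(\theta+n\alpha-\theta_j)\big|+a(\theta)+b(\theta+N\alpha)+\varepsilon_N(\theta),
$$
where $\|\varepsilon_N\|_{L^2}$ decays faster than every power of $N$.
\end{theorem}

\begin{proof}
By (ii) and the Diophantine condition, we may fix $\tau\geq2$ such that for large $N$ the closed discs of radius $N^{-\tau}$ around the points $\theta_j-n\alpha$, $0\leq n<N$, are disjoint. By Lemmas \ref{lem:count} and \ref{lem:location}, all but $O(d)$ of these points and all but $O(d)$ of the zeros of $F_N$ in the strip can be matched in pairs at distance at most $N^{-2}$.

On the lines $|\Im\theta|=\rho$ the function $G$ is real analytic with mean $\pi\rho$. On these lines we therefore have
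$$
\sum_zG(\theta-z)=S_NP(\theta)+O(d)=2\pi\kappa\rho N+O(d).
$$
With \eqref{eq:boundary} and \eqref{eq:harmonic}, this shows that $\eta_N=O(d)$ on the boundary of the strip. Hence its derivative along $\TT$ is $O(d)$, and its Fourier coefficients on $\TT$ satisfy $\widehat\eta_N(l)=O(d/|l|)$ for $l\neq0$.

For $l\neq0$, the $l$-th Fourier coefficient of $G(\cdot-z)$ on $\TT$ is
$$
-\frac1{2|l|}\,e(-l\,\Re z)\,e^{-2\pi|l\,\Im z|}.
$$
It is $O(1/|l|)$, and it is Lipschitz in $z$ uniformly in $l$. Put $R_N=\log|F_N|-NL-S_NP$. The matched pairs contribute $O(1/N)$ to $\widehat R_N(l)$, and the unmatched points and zeros contribute $O(d/|l|)$. So there is $N_0$ such that
\begin{equation}\label{eq:fourier}
|\widehat R_N(l)|\leq C\,\frac{(\log N)^{4/\sigma}}{|l|}\qquad(0<|l|\leq N,\ N\geq N_0).
\end{equation}

Let $g=f-L-P$, with $f$ from Lemma \ref{lem:additive}. It has mean zero, and $R_{2N}-R_N$ differs from $S_Ng(\cdot+N\alpha)$ by $O(1/N)$ in $L^2$. In the range of \eqref{eq:fourier} we get
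$$
\Big|\widehat g(l)\,\frac{e(Nl\alpha)-1}{e(l\alpha)-1}\Big|\leq C\,\frac{(\log N)^{4/\sigma}}{|l|}.
$$
We now choose $N$ in terms of $l$. The interval starting at $N_0+|l|$ of length $\|l\alpha\|_\TT^{-1}$ contains an integer $N$ with $\|Nl\alpha\|_\TT\geq\frac14$. For this integer $\log N\leq C\log(2|l|)$, because $\alpha$ is Diophantine. Thus
$$
\Big|\frac{\widehat g(l)}{e(l\alpha)-1}\Big|\leq C\,\frac{(\log(2|l|))^{4/\sigma}}{|l|}\qquad(l\neq0).
$$
The right side is square summable, so $g=b(\cdot+\alpha)-b$ for some real $b\in L^2(\TT)$. The theorem follows from Lemma \ref{lem:additive}, with $a=a_0-b$.
\end{proof}

\section{Existence of a limit law}\label{sec:law}

\subsection{Dependence of the phases on the parameters}

Eigenvalues of $H_{\alpha,\theta}$ are simple, and we always take eigenfunctions real and of norm one. Call $\psi$ \emph{centred} if $0$ is the smallest integer where $|\psi|$ is maximal and $\psi(0)>0$. Each orbit in (i) contains exactly one phase with a centred eigenfunction. From now on $\theta_j\in[0,1)$ denotes this phase and $\psi_j$ its eigenfunction. The \emph{slope} of an eigenfunction $\psi$ of $H_{\alpha,\theta}$ is
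$$
\beta=\sum_{n\in\ZZ}v'(\theta+n\alpha)\,\psi(n)^2 ,
$$
and $\beta_j$ denotes the slope of $\psi_j$. A regular pair is \emph{good} if all $\beta_j$ are nonzero.

The set of quadruples $(\alpha,E,\theta,\psi)$ with $H_{\alpha,\theta}\psi=E\psi$ and $\|\psi\|=1$ is closed in a Polish space. The sets of parameters used below are obtained from it by Borel conditions, projections and countable set operations. They belong to the $\sigma$-algebra generated by analytic sets, so they are Lebesgue measurable, and $\theta_j,\psi_j$ can be numbered measurably.

If $\psi,\tilde\psi$ are eigenfunctions for two potentials $V,\tilde V$ on $\ZZ$, with eigenvalues $E,\tilde E$, then self-adjointness gives
\begin{equation}\label{eq:HF}
(\tilde E-E)\langle\psi,\tilde\psi\rangle=\sum_n\big(\tilde V(n)-V(n)\big)\psi(n)\tilde\psi(n).
\end{equation}
We combine this with the elementary estimate
\begin{equation}\label{eq:taylor}
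\sum_n\big(v(\tilde\theta+n\alpha)-v(\theta+n\alpha)\big)\psi(n)\tilde\psi(n)
=(\tilde\theta-\theta)\big(\beta+O(|\tilde\theta-\theta|+\|\tilde\psi-\psi\|)\big).
\end{equation}

\begin{lemma}\label{lem:lipschitz}
\begin{enumerate}
\item[\rm(a)] Fix $\alpha$. The set of $(\theta,E)$ with a centred eigenfunction is a countable disjoint union of graphs $\{(\theta,\mathcal E(\theta)):\theta\in D\}$, where $D$ is Borel, $\mathcal E:\RR\to\RR$ is Lipschitz, and $\mathcal E'$ equals the slope almost everywhere on $D$.
\item[\rm(b)] Almost every pair in $\mathcal S_+$ is good.
\item[\rm(c)] Fix $E$. The set of $\alpha$ such that $(\alpha,E)$ is good is a countable union of measurable sets on which $\kappa$ is constant and all $\theta_j$ are Lipschitz functions of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The triples $(\theta,E,\psi)$ with $\psi$ centred form a separable metric space. Partition it into countably many Borel pieces within which $\langle\psi,\tilde\psi\rangle\geq\frac12$. By \eqref{eq:HF}, on each piece $E$ is a Lipschitz function of $\theta$, and so $\theta$ determines the triple. Extend this function to a Lipschitz function $\mathcal E$ on $\RR$. All but countably many triples are not isolated in their piece. At such a triple, \eqref{eq:HF} and \eqref{eq:taylor} give a sequence of difference quotients of $\mathcal E$ tending to $\beta$. So $\mathcal E'(\theta)=\beta$ whenever this derivative exists.

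(b) A Lipschitz function maps null sets, and the set where its derivative vanishes, to null sets. By (a), for each $\alpha$ the energies that have a centred eigenfunction of slope zero form a null set. Now use Theorem \ref{th:GJ} and Fubini's theorem.

(c) It suffices to treat a set on which $\kappa$ is constant and, for some $M$ and all $j$, we have $|\beta_j|\geq1/M$ and $\sum n^2\psi_j(n)^2\leq M^2$. By separability we may also assume that each $(\theta_j,\psi_j)$ stays in a ball so small that the error term inside the last bracket of \eqref{eq:taylor} is at most $1/(2M)$. For two frequencies $\alpha,\tilde\alpha$ in this set, \eqref{eq:HF} with $\tilde E=E$ and \eqref{eq:taylor} give
$$
\frac{|\tilde\theta_j-\theta_j|}{2M}\leq\sum_n\big|v(\tilde\theta_j+n\tilde\alpha)-v(\tilde\theta_j+n\alpha)\big|\,|\psi_j(n)\tilde\psi_j(n)|\leq M\|v'\|_\infty|\tilde\alpha-\alpha|. \qedhere
$$
\end{proof}

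\subsection{Small denominators via a joint equidistribution result for Farey fractions}

For a Lipschitz function $\phi:\RR\to\RR$, put
$$
\omega_\phi(\alpha)=\sum_{d\geq1\,:\ d\phi(\alpha)\in\ZZ+\alpha\ZZ}\frac{\mu(d)}{d^2},
$$
where $\mu$ is the M\"obius function. The next lemma gives the joint distribution of a Farey fraction $p/q$ and of $q\phi(p/q)$ modulo one, down to any scale larger than the mean spacing of the fractions. In dynamical terms it concerns Farey points on an expanding horocycle, as in \cite{Mar13}, lifted by $\phi$ to the space of affine lattices. Lipschitz lifts of the whole horocycle are treated in \cite{DMS17} using Ratner's theorem. The case needed here has a direct proof.

\begin{lemma}\label{lem:farey}
Let $\phi$ be Lipschitz, and let $w\in C_c^\infty((1,2))$ satisfy $\int w(x)\,dx/x=1$. Let $\Psi_Q:\RR\to\CC$ be uniformly bounded and supported in $[0,1]$, with $\Lip(\Psi_Q)=o(Q^2)$. Then, as $Q\to\infty$,
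$$
\sum_{\gcd(p,q)=1}\frac{w(q/Q)}{q^2}\,\Psi_Q\Big(\frac pq\Big)\,e\Big(q\,\phi\Big(\frac pq\Big)\Big)=\int_0^1\Psi_Q(\alpha)\,\omega_\phi(\alpha)\,d\alpha+o(1).
$$
\end{lemma}

\begin{proof}
Let $Z$ be the same sum without the coprimality condition. We claim that
\begin{equation}\label{eq:Z}
Z=\int_{\{\alpha\,:\,\phi(\alpha)\in\ZZ+\alpha\ZZ\}}\Psi_Q(\alpha)\,d\alpha+o(1).
\end{equation}
The lemma follows from this by M\"obius inversion. Indeed the $d$-th term is $\mu(d)d^{-2}$ times a sum of the type $Z$, with $Q/d$ and $d\phi$ in place of $Q$ and $\phi$, and these sums are uniformly bounded.

Fix $k\in C_c^\infty(\RR)$ with $\int k=1$, and fix $M\geq1$. Multiply each term of $Z$ by
$$
1=\frac{qQ}M\int k\Big(\frac{Q(q\alpha-p)}M\Big)\,d\alpha .
$$
On the support of the integrand $\alpha-p/q=O(M/Q^2)$. We may therefore replace $p/q$ by $\alpha$ in $\Psi_Q$ and in $\phi$, at a total cost $o(1)$. Poisson summation in $p$ then gives
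$$
Z=\sum_{n\in\ZZ}\widehat k\Big(\frac{nM}Q\Big)\int_0^1\Psi_Q(\alpha)\,D_Q(\phi(\alpha)+n\alpha)\,d\alpha+o(1),
\qquad D_Q(\xi)=\sum_q\frac{w(q/Q)}q\,e(q\xi).
$$
We have $|D_Q(\xi)|\leq C(1+Q\|\xi\|_\TT)^{-2}$ and $D_Q(0)\to1$.

Let $n_0=2\Lip(\phi)+1$. For $|n|>n_0$, the map $\alpha\mapsto\phi(\alpha)+n\alpha$ is monotone, with slopes of absolute value between $|n|/2$ and $2|n|$. So the $n$-th integral is $O(1/Q)$, and these $n$ contribute $O(1/M+1/Q)$ in total. For such $n$, the set $\{\alpha\in[0,1]:\phi(\alpha)+n\alpha\in\ZZ\}$ is finite. For $|n|\leq n_0$, the function $D_Q(\phi(\alpha)+n\alpha)$ converges boundedly to the indicator function of the corresponding set. An irrational $\alpha$ lies in at most one of these sets. Letting $Q$ and then $M$ tend to infinity proves \eqref{eq:Z}.
\end{proof}

Let $\varphi:\RR\to\RR^m$ be Lipschitz. Given $\alpha$, attach to each reduced fraction $p/q$ with $1\leq q\leq N$ the point
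$$
(s,z,x,y)=\Big(\frac{\log q}{\log N},\ q(q\alpha-p)\log N,\ q\varphi(\alpha),\ Nq\alpha\Big)\in[0,1]\times\RR\times\TT^m\times\TT .
$$
Let $\Pi_N(\alpha)$ be the configuration of these points.

\begin{proposition}\label{prop:poisson}
Let $B\subset[0,1]$ have positive measure. Suppose that the group $\{c\in\ZZ^m:c\cdot\varphi(\alpha)\in\ZZ+\alpha\ZZ\}$ equals a fixed group $R$ for almost every $\alpha\in B$. Then there is a probability measure $\nu_R$ on $\TT^m$ with
\begin{equation}\label{eq:nu}
\int e(c\cdot x)\,d\nu_R(x)=\frac{\pi^2}6\sum_{d\geq1\,:\ dc\in R}\frac{\mu(d)}{d^2}\qquad(c\in\ZZ^m).
\end{equation}
For $\alpha$ uniform in $B$, the process $\Pi_N$ converges in law to the Poisson process of intensity $\frac6{\pi^2}\,ds\,dz\,d\nu_R(x)\,dy$.
\end{proposition}

\begin{proof}
We show that for each $n$ the $n$-th factorial moment measure of $\Pi_N$ converges vaguely to the $n$-th power of the stated intensity. This implies the convergence in law. The case $n=1$ of the computation also shows that $\nu_R$ exists, since a limit of positive measures is positive.

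\smallskip
\emph{Step 1: an upper bound.} Fix $K>0$. Let $I(p/q)$ be the interval of those $\alpha$ for which $|z|\leq K$. Its length is $2K/(q^2\log N)$. Given $p/q$, consider the fractions $p'/q'\neq p/q$ such that $q'\geq q$, $Q\leq q'<2Q$ and $I(p'/q')$ meets $I(p/q)$. They lie within $|I(p/q)|$ of $p/q$, and together with $p/q$ they are $(2Q)^{-2}$-separated. So there are at most $8Q^2|I(p/q)|$ of them, and their intervals have total length at most $16K|I(p/q)|/\log N$. Sum over dyadic ranges and iterate. For any intervals $T_1,\dots,T_n\subset[0,1]$ we get
\begin{equation}\label{eq:upper}
\sum\big|[0,1]\cap I(p_1/q_1)\cap\dots\cap I(p_n/q_n)\big|\leq C_{n,K}\prod_{i=1}^n\Big(|T_i|+\frac1{\log N}\Big),
\end{equation}
where the sum is over distinct fractions with $\log q_i/\log N\in T_i$.

In particular, all moments of the number of points with $|z|\leq K$ are bounded. Also, no limit of the factorial moment measures charges a Lebesgue null set of $(s_1,\dots,s_n)$. It is therefore enough to consider closed intervals $T_1<\dots<T_n$ in $(0,1)$ such that the $2n$ intervals $2T_i$ and $1+T_i$ are pairwise disjoint. For $g_i\in C_c^\infty(\RR)$, $c_i\in\ZZ^m$ and $b_i\in\ZZ$, put
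$$
V_i(\alpha)=\sum_{(s,z,x,y)\in\Pi_N(\alpha),\ s\in T_i}g_i(z)\,e(c_i\cdot x+b_iy),
\qquad
\overline V_i(\alpha)=|T_i|\,\omega_{c_i\cdot\varphi}(\alpha)\int g_i .
$$
We shall prove that for every bounded measurable $\chi$ on $[0,1]$,
\begin{equation}\label{eq:goal}
\int_0^1\chi\,V_1\cdots V_n\,d\alpha\longrightarrow
\begin{cases}\int_0^1\chi\,\overline V_1\cdots\overline V_n\,d\alpha&\text{if all }b_i=0,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
With $\chi=\mathbf 1_B/|B|$, this is the required limit.

The $V_i$ are bounded in $L^p([0,1])$ for every finite $p$. For large $N$, only convergents of $\alpha$ contribute to $V_i(\alpha)$, so there are $O(\log N)$ nonzero terms. Hence $\Lip(V_i)\leq N^{2\max T_i+o(1)}$ if $b_i=0$, and $\Lip(V_i)\leq N^{1+\max T_i+o(1)}$ in all cases.

\smallskip
\emph{Step 2: removing the last factor.} Suppose that $b_n=0$, and that $1+T_i<2T_n$ whenever $b_i\neq0$. We claim that
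\begin{equation}\label{eq:peel}
\int_0^1\chi\,V_1\cdots V_{n-1}\,(V_n-\overline V_n)\,d\alpha\longrightarrow0 .
\end{equation}
By the moment bounds, we may assume that $\chi\in C_c^\infty((0,1))$, and we may replace $V_1\cdots V_{n-1}$ by its nearest point in a large fixed disc of $\CC$. The factor $\Psi$ in front of $V_n-\overline V_n$ is then bounded, and $\Lip(\Psi)\leq N^{2t-\delta}$ for some $\delta>0$, where $T_n=[t,t']$. Write $\phi=c_n\cdot\varphi$. On the support of the term of $V_n$ indexed by $p/q$, both $\Psi$ and $q\phi$ vary by $o(1)$. So
$$
\int\Psi V_n\,d\alpha=\frac{\int g_n}{\log N}\sum_{\substack{\gcd(p,q)=1\\N^t\leq q\leq N^{t'}}}\frac1{q^2}\,\Psi\Big(\frac pq\Big)\,e\Big(q\,\phi\Big(\frac pq\Big)\Big)+o(1).
$$
The indicator function of the range of $q$ equals $\int_{N^t}^{N^{t'}}w(q/Q)\,dQ/Q$, except for $q$ within a factor $2$ of an endpoint, and these $q$ contribute $O(1/\log N)$. Lemma \ref{lem:farey} applies uniformly for $Q\geq N^t$, and gives \eqref{eq:peel}.

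\smallskip
\emph{Step 3: conclusion.} After using \eqref{eq:peel}, we absorb $\overline V_n$ into $\chi$ and repeat with $n-1$ factors. If all $b_i$ vanish, this proves \eqref{eq:goal}.

Otherwise let $i$ be the largest index with $b_i\neq0$. Since $2T_i<1+T_i$, Step 2 applies as long as $2T_n>1+T_i$. We are thus reduced to the case where $n\geq i$ and $2T_n<1+T_i$. Again we may take $\chi\in C_c^\infty((0,1))$. Expand $\chi V_1\cdots V_n$ as a sum over $n$-tuples of fractions. Each term is $e(N\alpha\sum_jb_jq_j)$ times a function with Lipschitz constant $O(q_n^2\log N)$, supported in one of the sets in \eqref{eq:upper}. We have $|\sum_jb_jq_j|\geq q_i/2$ for large $N$. Integration by parts and \eqref{eq:upper} bound the whole integral by $N^{2\max T_n-1-\min T_i+o(1)}$, which tends to zero.
\end{proof}

\subsection{The Cauchy law}

For a good pair $(\alpha,E)$, define its \emph{group of relations}
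$$
R(\alpha,E)=\Big\{c\in\ZZ^{2\kappa}:\ \sum_jc_j=0,\ \ \sum_jc_j\theta_j\in\ZZ+\alpha\ZZ\Big\}.
$$
With $R=R(\alpha,E)$ and $\nu_R$ as in \eqref{eq:nu}, put
\begin{equation}\label{eq:gamma}
W(x,y)=\sum_{j=1}^{2\kappa}\big(\Cl(x_j+y)-\Cl(x_j)\big),\qquad
\gamma(\alpha,E)=\frac3{\pi^2}\iint|W(x,y)|\,d\nu_R(x)\,dy .
\end{equation}
The following theorem is our main result. Its proof shows that $\nu_R$ exists for almost every pair.

\begin{theorem}\label{th:cauchy}
Let $v$ be analytic and nonconstant. The following holds for almost every $E\in\RR$. Let $\alpha$ have an absolutely continuous law $\mathbf m$ carried by $\{\alpha:(\alpha,E)\in\mathcal S_+\}$, and let $\theta$ be uniform in $\TT$ and independent of $\alpha$. Then for every $t\in\RR$,
$$
\lim_{N\to\infty}\mathbb E\exp\Big(it\,\frac{\log\|A_N(\theta)\|-NL(\alpha,E)}{\log N}\Big)=\int e^{-\gamma(\alpha,E)|t|}\,d\mathbf m(\alpha).
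$$
Moreover $0<\gamma(\alpha,E)<\infty$ for $\mathbf m$-almost every $\alpha$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:lipschitz}(b), for almost every $E$ the pair $(\alpha,E)$ is good for almost every $\alpha$ with $(\alpha,E)\in\mathcal S_+$. Fix such an $E$. There are only countably many possible groups $R$. By Lemma \ref{lem:lipschitz}(c), and by approximating the density of $\mathbf m$ in $L^1$, we may assume that $\mathbf m$ is uniform on a set $B$ of positive measure on which $\kappa$ and $R$ are constant and the $\theta_j$ are Lipschitz. Extend the $\theta_j$ to Lipschitz functions on $\RR$.

By Theorem \ref{th:product}, for each $\alpha\in B$ the difference $\log\|A_N\|-NL-S_NP$ is bounded in $L^2(\TT)$. After division by $\log N$, it tends to zero in probability on $B\times\TT$, by dominated convergence. It remains to study
\begin{equation}\label{eq:series}
S_NP(\theta)=-\sum_{l\geq1}\frac1l\,\Re\Big(\frac{e(Nl\alpha)-1}{e(l\alpha)-1}\sum_je\big(l(\theta-\theta_j)\big)\Big).
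\end{equation}

Fix $K\geq1$. Call $l$ \emph{resonant} if $l\leq N$ and $l\,\|l\alpha\|_\TT\log N\leq K$. For fixed $\alpha$, the terms of \eqref{eq:series} are orthogonal in $L^2(\TT)$. So the sum of the nonresonant terms has mean square at most
\begin{equation}\label{eq:nonresonant}
C\sum_{l\leq N}\frac1{l^2}\int_{\|\xi\|_\TT>K/(l\log N)}\frac{d\xi}{\|\xi\|_\TT^2}+C\sum_{l>N}\frac N{l^2}\leq C\,\frac{(\log N)^2}K+C,
\end{equation}
with $C$ independent of $K$.

Put $\varphi(\alpha)=(\theta-\theta_j(\alpha))_j$. For given $\alpha$, a relation $c\cdot\varphi(\alpha)\in\ZZ+\alpha\ZZ$ with $\sum c_j\neq0$ holds for only countably many $\theta$. By Fubini's theorem, for almost every $\theta$ the assumption of Proposition \ref{prop:poisson} holds with the group $R$. So $\Pi_N$ has the stated Poisson limit when $(\alpha,\theta)$ is uniform in $B\times\TT$.

For large $N$, the resonant $l$ correspond bijectively, through $l=hq$, to the pairs made of a reduced fraction $p/q$ and an integer $h\geq1$ with $h^2|z|\leq K$ and $hq\leq N$. For these,
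$$
e(l\alpha)-1=2\pi ih(q\alpha-p)\,(1+o(1)).
$$
If $\varepsilon$ is small and $N$ is large, then with probability close to one all points of $\Pi_N$ with $|z|\leq K$ satisfy $|z|\geq\varepsilon$ and $s\leq1-\varepsilon$. The condition $hq\leq N$ is then automatic. Hence the sum of the resonant terms, divided by $\log N$, differs from the sum over $\Pi_N$ of
$$
\Phi_K(z,x,y)=-\frac1{2\pi z}\sum_{h\geq1\,:\ h^2|z|\leq K}\ \sum_j\frac{\sin2\pi h(x_j+y)-\sin2\pi hx_j}{h^2}
$$
by a quantity that tends to zero in probability.

The function $\Phi_K$ vanishes for $|z|>K$ and is continuous almost everywhere for the limiting intensity. So its sum over $\Pi_N$ converges in law to its sum over the Poisson process. As $\Phi_K$ is odd in $z$, this limit has characteristic function
$$
\exp\Big(-\frac6{\pi^2}\iiint\big(1-\cos(t\,\Phi_K)\big)\,dz\,d\nu_R(x)\,dy\Big).
$$
When $K\to\infty$ we have $\Phi_K\to-W/(2\pi z)$, with $|\Phi_K|\leq C/|z|$. Since $\int_\RR(1-\cos(u/z))\,dz=\pi|u|$, the characteristic function tends to $e^{-\gamma|t|}$, with $\gamma$ as in \eqref{eq:gamma}. Together with \eqref{eq:nonresonant}, this proves the convergence.

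The scale $\gamma$ is finite because $W$ is bounded. For fixed $x$ and $h\geq1$, the $h$-th Fourier coefficient of $W(x,\cdot)$ is a nonzero multiple of $\sum_je(hx_j)$. By Newton's identities these power sums do not all vanish. So $W(x,\cdot)$ is never identically zero, and $\gamma>0$.
\end{proof}

\section{The scale of the limit law}\label{sec:scale}

When $R=\{0\}$, the measure $\nu_R$ is the Haar measure. The scale is then
$$
\gamma_\kappa=\frac3{\pi^2}\int_{\TT^{2\kappa+1}}\Big|\sum_{j=1}^{2\kappa}\big(\Cl(x_j+y)-\Cl(x_j)\big)\Big|\,dx\,dy ,
$$
which depends only on the acceleration. Relations can occur, for instance when $v$ has period $\frac12$. We exclude them in two situations.

\begin{lemma}\label{lem:kappa1}
For every $v$, almost every good pair with $\kappa=1$ has $R=\{0\}$.
\end{lemma}

\begin{proof}
Fix a Diophantine $\alpha$, and let $J$ be a Borel set of energies for which $(\alpha,E)$ is good and $\kappa=1$. By Lemma \ref{lem:lipschitz}(a) and the area formula, $\int_J(\sgn\beta_1+\sgn\beta_2)\,dE$ equals the integral over $\theta$ of the sum of the slopes of the centred eigenfunctions of $H_{\alpha,\theta}$ with eigenvalue in $J$. Insert the definition of the slope, and shift $\theta$ by $n\alpha$ in the $n$-th term. Since the spectrum in $J$ is almost surely pure point, we find
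$$
\int_J(\sgn\beta_1+\sgn\beta_2)\,dE=\int_\TT v'(\theta)\,\langle\delta_0,\mathbf 1_J(H_{\alpha,\theta})\delta_0\rangle\,d\theta .
$$
As a function of an arbitrary Borel set $J\subset\RR$, the right side is a compactly supported signed measure. By cyclicity of the trace per unit volume, its $k$-th moment is
$$
\frac1{k+1}\int_\TT\partial_\theta\langle\delta_0,H_{\alpha,\theta}^{k+1}\delta_0\rangle\,d\theta=0 .
$$
So this measure vanishes, and $\beta_1\beta_2<0$ for almost every energy under consideration.

If $R\neq\{0\}$, then $\theta_1-\theta_2$ belongs to the countable set $\mathbb Q+\alpha\mathbb Q$. Fix its value, and consider the separable space of tuples $(E,\theta_1,\theta_2,\psi_1,\psi_2)$ with this value and with $\beta_1\beta_2<0$. As one tuple tends to another, \eqref{eq:HF} and \eqref{eq:taylor} give
$$
\tilde E-E=(\beta_1+o(1))(\tilde\theta_1-\theta_1)=(\beta_2+o(1))(\tilde\theta_1-\theta_1).
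$$
Hence $E$ is locally constant on this space, and takes only countably many values.
\end{proof}

Let $(u_k)_{k\geq0}$ be the sequence $1,\cos2\pi\theta,\sin2\pi\theta,\cos4\pi\theta,\dots$ By a \emph{random perturbation} of an analytic function $v_0$ we mean $v=v_0+\sum_kt_ku_k$, where the $t_k$ are independent, have no atoms, and satisfy $|t_k|\leq Ce^{-ck}$.

\begin{lemma}\label{lem:typical}
For almost every random perturbation, almost every good pair has $R=\{0\}$.
\end{lemma}

\begin{proof}
By Fubini's theorem we may fix $(\alpha,E)$. We may also fix $\kappa$, a vector $c\in\ZZ^{2\kappa}\smallsetminus\{0\}$ and a number $\xi\in\ZZ+\alpha\ZZ$. We must show that with probability zero the pair is good, has acceleration $\kappa$, and satisfies $\sum c_j\theta_j=\xi$. The orbits of the $\theta_j$ are disjoint, so the finite signed measure
$$
\sum_j\frac{c_j}{\beta_j}\sum_n\psi_j(n)^2\,\delta_{\theta_j+n\alpha}
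$$
on $\TT$ is nonzero. Its integral $D_k$ against $u_k$ is thus nonzero for some $k$, and we may fix this $k$ too.

Freeze all coefficients except $t_k$. Consider the separable space of tuples $(t_k,(\theta_j,\psi_j)_j)$ that come from good pairs and satisfy $\sum c_j\theta_j=\xi$ and $D_k\neq0$. As one tuple tends to another, \eqref{eq:HF} and \eqref{eq:taylor} give
$$
\tilde\theta_j-\theta_j=-(\tilde t_k-t_k)\Big(\frac1{\beta_j}\sum_nu_k(\theta_j+n\alpha)\psi_j(n)^2+o(1)\Big).
$$
Multiplying by $c_j$ and summing, we get $(\tilde t_k-t_k)(D_k+o(1))=0$. So $t_k$ is locally constant on this space and takes only countably many values. These have probability zero.
\end{proof}

\begin{corollary}\label{cor:scale}
We have $\gamma(\alpha,E)=\gamma_1$ for almost every $(\alpha,E)\in\mathcal S_+$ with $\kappa=1$. For almost every random perturbation, $\gamma(\alpha,E)=\gamma_{\kappa(\alpha,E)}$ almost everywhere on $\mathcal S_+$. As $\kappa\to\infty$,
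$$
\gamma_\kappa\sim\sqrt{\frac{\kappa}{3\pi}} .
$$
\end{corollary}

\begin{proof}
The first two claims follow from Lemmas \ref{lem:kappa1} and \ref{lem:typical}. For fixed $y\in[0,1]$ and $x$ uniform, $W(x,y)$ is a sum of $2\kappa$ independent, identically distributed variables with mean zero and variance
$$
\sum_{h\geq1}\frac{1-\cos2\pi hy}{h^4}=\frac{\pi^4}3\,y^2(1-y)^2 .
$$
The second moments of $W/\sqrt\kappa$ are bounded, so the central limit theorem and dominated convergence give
$$
\frac{\gamma_\kappa}{\sqrt{2\kappa}}\longrightarrow\frac3{\pi^2}\sqrt{\frac2\pi}\;\frac{\pi^2}{\sqrt3}\int_0^1y(1-y)\,dy=\frac1{\sqrt{6\pi}} . \qedhere
$$
\end{proof}

For the almost Mathieu operator with $\lambda>1$, we have $L=\log\lambda$ and $\kappa=1$ on the whole spectrum \cite{Avi15}. Theorem \ref{th:cauchy} and Corollary \ref{cor:scale} therefore give the Cauchy law of scale $\gamma_1$ at almost every fixed energy. Conditioning on $E$ and integrating completes the proof of Theorem \ref{th:intro}.

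\section{Further questions}

Our limit law requires a random frequency, whereas Theorem \ref{th:product} holds at each Diophantine frequency. For a fixed frequency of bounded type, such as the golden mean, we expect Gaussian fluctuations of size $\sqrt{\log N}$ for most $N$. Theorem \ref{th:product} reduces this to a question about scalar products of sines, which we have not settled.

It would be interesting to know whether symmetries of $v$ are the only source of nontrivial groups $R$ on sets of positive measure. Such a classification would make the scale in Theorem \ref{th:cauchy} explicit for every potential.

Finally, one may ask for the same results for general analytic $\SL_2(\RR)$ cocycles, and for several frequencies. The first case calls for an analogue of Theorem \ref{th:GJ}. In the second, the points $\theta_j$ should be replaced by hypersurfaces, and we do not know the order of the fluctuations.

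\end{document}
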